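\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{fullpage}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\VV}{\mathbb{V}}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\calB}{\mathcal{B}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\calR}{\mathcal{R}}
\newcommand{\calS}{\mathcal{S}}
\newcommand{\MB}{M_{\mathrm{B}}}
\newcommand{\MD}{M_{\mathrm{Dol}}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\ii}{\mathrm{i}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\spec}{spec}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

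\begin{document}

\title{Harmonic maps of punctured surfaces and the geometric P=W conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the geometric P=W conjecture of Katzarkov, Noll, Pandit and Simpson for generic $\GL_n$-character varieties of punctured Riemann surfaces with regular semisimple local data. The rank and genus are arbitrary, apart from the once-punctured torus in rank two, and the singularities may be tame or wild. The conjecture identifies the Hitchin map at infinity, up to homotopy, with the projection to the dual boundary complex. We obtain the identification by showing that a rescaled Hitchin map converges along every degeneration which defines a valuation. The necessary estimates come from Huang's comparison of Dirichlet solutions on a compact exhaustion with a free boundary problem on the ends, which we carry out in higher rank and uniformly in the Stokes data.
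\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main results}

When a local system on a Riemann surface degenerates, we can record the growth rates of its algebraic invariants, or we can record the shape of its harmonic map. Do the two records contain the same topological information?

To make this precise, let $X$ be a compact Riemann surface of genus $g$, let $P\subset X$ be a non-empty finite set, and let $n\geq 2$. The \emph{Betti space} $\MB$ parameterizes rank $n$ local systems on $X\setminus P$ with prescribed local data, together with Stokes data at the irregular singularities. In our setting it is a smooth affine variety, whose dimension we call $d$. The boundary of a simple normal crossings compactification of $\MB$ has a dual complex $\DD$. On the complement $N$ of a large compact set there is a map
$$\alpha:N\rightarrow \DD$$
which records the boundary divisors that a point is close to.

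Each point of $\MB$ also has an equivariant harmonic map to $\GL_n(\C)/\mathrm{U}(n)$. The characteristic polynomial of its Higgs field, the higher rank version of the Hopf differential, defines the \emph{Hitchin map} $h:\MB\rightarrow\calA$. This is a proper map to an affine space of real dimension $d$. Radial projection gives
$$\overline h:N\rightarrow S^{d-1}.$$
The map $\alpha$ is algebraic in origin and does not involve the conformal structure of $X$, whereas $\overline h$ is defined by solving a nonlinear equation on $X$.

\begin{conjecture}[Geometric P=W; \cite{KNPS15}, \cite{Si16}]\label{conj}
There is a homotopy equivalence $\Phi:\DD\rightarrow S^{d-1}$ such that $\Phi\circ\alpha$ is homotopic to $\overline h$.
\end{conjecture}

Throughout, the local data are \emph{regular}. This means that each puncture is either \emph{tame}, with regular semisimple monodromy, or \emph{wild}, with an unramified irregular type whose leading coefficient is regular semisimple. We also assume the usual genericity condition on eigenvalues, and that $d>0$. The definitions are in \S\ref{s:defs}.

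\begin{theorem}\label{t:factor}\emph{(Factorization)}
There is a continuous map $\Phi:\DD\rightarrow S^{d-1}$ such that $\Phi\circ\alpha$ is homotopic to $\overline h$ outside a compact subset of $\MB$.
\end{theorem}

\begin{theorem}\label{t:equiv}\emph{(Equivalence)}
Leave aside the case of rank two on a torus with a single, tame, puncture. Then $\Phi$ is a homotopy equivalence. Hence Conjecture \ref{conj} holds.
\end{theorem}

\subsection{Background}

\subsubsection{History of the conjecture}
Katzarkov, Noll, Pandit and Simpson proposed Conjecture \ref{conj} as a geometric counterpart of the cohomological P=W conjecture. It has two parts: that $\DD$ is a homotopy sphere, and that $\alpha$ agrees with the Hitchin map.

The first part concerns $\MB$ alone. Simpson proved it in rank two on the punctured sphere \cite{Si16}. Building on Mellit's cell decompositions \cite{Me19}, Su proved it for generic tame character varieties with at least one regular conjugacy class \cite{Su23}, and for a class of wild ones on the sphere with one singularity \cite{Su21}.

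The earlier cases of the second part that we know of have low rank or low genus. Szab\'o \cite{Sz19} and N\'emethi--Szab\'o \cite{NS22} treated the Painlev\'e spaces, where $n=d=2$. Mauri, Mazzon and Stevenson treated compact curves in genus one or rank one \cite{MMS22}. Our main contribution is the second part in arbitrary rank and genus. We use Su's theorem for the first part when all punctures are tame, and prove the first part when some puncture is wild.

The suggestion that harmonic maps to buildings should link the two boundaries is due to \cite{KNPS15}, and has a rank two predecessor in \cite{DDW00}. Mochizuki \cite{Mo16} and Sagman--Smillie \cite{SS25} showed that limits of spectral curves can be read from the limiting maps. Our Lemma \ref{l:wkb} is a weak form of their results, for which we include a short proof. Compactification by valuations goes back to Morgan and Shalen \cite{MS84}; see \cite{BJ17} for its relation to dual complexes.

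\subsubsection{Remark on approach}
Our harmonic maps generally have infinite energy, and we must control them while their Stokes data diverge. For this we use the method by which Huang constructed harmonic maps from punctured surfaces onto ideal polygons \cite{Hu16}. He solves Dirichlet problems on a compact exhaustion, with boundary values taken from a model of the end. He then bounds the energy on the annular part from below by that of a \emph{parachute map}, whose inner boundary is free and which he studies by doubling. What remains is an upper bound for the energy on the core. The same comparison was used for maps to trees by Gupta and Wolf \cite{GW16}, and for prescribed Scherk ends by Li, Liu and Xu \cite{LLX26}.

In those papers the comparison proves existence. Here existence is known, and the comparison serves to approximate the Hitchin map, uniformly at infinity, by means of a Dirichlet problem on a \emph{fixed compact} surface. Such a problem has a unique solution in a building as well, and Theorem \ref{t:factor} follows from this uniqueness.

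\subsubsection{Remark on technique}
Three further points make the method work.
\begin{enumerate}
\item We multiply the irregular types by a parameter $\tau\geq1$ and let $\tau$ grow with the point of $\MB$. This changes neither $\MB$ nor the homotopy class of $\overline h$, and it keeps the ends and the core on the same scale.
\item We double the exponents of the end to obtain an explicit parachute. Its energy comparison is proved by a calibration, one Stokes sector at a time. The terms between adjacent sectors have a sign (Lemma \ref{l:parachute}).
\item Huang deduces his Energy Estimate from a Bounded Core Lemma. The calibration lets us argue in the opposite order, and no symmetry is needed.
\end{enumerate}

\subsection{Organization of the paper}
Notation and quoted results are collected in \S\ref{s:prelim}. In \S\ref{s:factor} we prove Theorem \ref{t:factor}, taking three estimates for granted. In \S\ref{s:equiv} we prove Theorem \ref{t:equiv}, and in \S\ref{s:example} we spell out an example. The three estimates are proved in \S\ref{s:toy}.

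\section{Preliminaries and notation}\label{s:prelim}

\subsection{Definitions}\label{s:defs}

\subsubsection{The target}
Let $\calS=\GL_n(\C)/\mathrm U(n)$ be the space of Hermitian norms on $\C^n$, and let $o$ be the standard norm. The \emph{vector distance} $\vec d(u,v)=(d_1\geq\dots\geq d_n)$ is defined by
$$d_1+\dots+d_m=\log\sup_{0\neq y\in\Lambda^m\C^n}\|y\|_v/\|y\|_u .$$
Its Euclidean length is the Riemannian distance, which has non-positive curvature. We regard the derivative of a map $u$ into $\calS$ as the Hermitian matrix of one-forms satisfying $d\log\|y\|_u=\langle du\cdot y,y\rangle_u/\|y\|_u^2$. The connection $\nabla=d+du$ is unitary. When $u$ is harmonic, its \emph{Higgs field} $\varphi^u=(du)^{1,0}$ is holomorphic. We write $\chi(\varphi)$ for the tuple of coefficients of the characteristic polynomial of $\varphi$.

\subsubsection{The local data}
Near each $p\in P$ choose a coordinate $z$ with $z(p)=\infty$, so that the \emph{ends} $\{|z|\geq1\}$ are disjoint. We usually omit $p$ from the notation. At each puncture fix numbers $t_1,\dots,t_n\in\C^*$ and polynomials $q_1,\dots,q_n$ in $z$ without constant term, of one of two kinds.
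\begin{itemize}
\item \emph{Tame:} the $q_i$ vanish and the $t_i$ are distinct. We set $k=0$.
\item \emph{Wild:} $q_i=c_iz^k+(\text{lower order terms})$, where $k\geq1$ and the $c_i$ are distinct.
\end{itemize}
The data are \emph{generic} if the product of all the $t_{p,i}$ is $1$, while for $0<m<n$ no choice of $m$ of them at each puncture has product $1$. Put
$$\mu_i=-\frac{\log|t_i|}{2\pi},\qquad D=\sum_{p}(k_p+1)p,\qquad d=2n^2(g-1)+n(n-1)\deg D+2.$$
At a wild puncture choose angles $\vartheta_j=\vartheta_0+j\pi/k$, $j\in\Z$, such that the numbers
$$b_{j,i}=\re(c_ie^{\ii k\vartheta_j})=(-1)^jb_{0,i},\qquad 1\leq i\leq n,$$
are distinct.

\subsubsection{The Betti space}
Fix a lift of each end to the universal cover of $X\setminus P$. Let $\delta_p$ be the deck transformation adding $2\pi$ to $\arg z$. A \emph{framed Stokes representation} $a$ consists of a homomorphism $\rho:\pi_1(X\setminus P)\rightarrow\GL_n(\C)$ and the following bases of $\C^n$. At a tame puncture there is one basis, with $\rho(\delta_p)e_i=t_ie_i$. At a wild puncture there is a basis $e_j=(e_{j,i})_i$ for each sector $\vartheta_j\leq\arg z\leq\vartheta_{j+1}$, with
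\begin{equation}\label{e:stokes}
e_{j,i}-e_{j-1,i}\in\operatorname{span}\{e_{j-1,l}: b_{j,l}<b_{j,i}\},\qquad \rho(\delta_p)e_{j,i}=t_i\,e_{j+2k,i}.
\end{equation}
We treat a tame end as a single sector. Ordered by increasing $b_{j,i}$, the bases $e_{j-1}$ and $e_j$ define the same flag $\calF_j$. Consecutive flags are transverse.

These data form an affine variety $\calR$. Let $T$ be the diagonal torus. The group $(\GL_n\times T^P)/\C^*$ acts on $\calR$ by changing coordinates and rescaling bases. By genericity the action is free, and $\calR$ is a principal bundle over a smooth affine variety $\MB$ of dimension $d$ \cite{Bo14}. The group is isomorphic to the product of $\GL_n$ and a torus, so this bundle has Zariski local sections.

Let $|a|$ be $1$ plus the logarithm of the largest norm among the following matrices and their inverses: the images of fixed generators under $\rho$, and the bases $e_j$ for $0\leq j\leq 2k$. For $x\in\MB$ let $|x|=1+\sum_l\log^+|F_l(x)|$, where the $F_l$ are fixed generators of the coordinate ring. If $a$ represents $x$, then $|x|\leq C|a|$.

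\subsubsection{The dual complex}
Take a smooth projective compactification of $\MB$ whose boundary $\bigcup E_i$ has simple normal crossings and connected intersections. Let $\sigma_i$ be a section defining $E_i$, choose Hermitian metrics, and put $y_i=\max(0,-\log\|\sigma_i\|-c)$ for a large constant $c$. Near infinity, $\alpha=(y_i)/\sum y_i$ takes values in the dual complex $\DD$. It maps each neighborhood of infinity onto $\DD$. Up to homotopy, the pair $(\DD,\alpha)$ is independent of the choices; see \cite{Pay13}, \cite{Si16}, \cite{MMS22}.

\subsection{Previous results}

\subsubsection{Nonabelian Hodge theory}
Let $L=K_X(D)$, and set
$$\VV=\bigoplus_{m=1}^nH^0(X,L^m)\ \supset\ \VV_0=\bigoplus_{m=1}^nH^0(X,L^m(-D)).$$
Then $\dim_\C\VV_0=d/2$. We fix a norm on $\VV$. The following is due to Simpson \cite{Si90} in the tame case, and to Sabbah \cite{Sab99} and Biquard--Boalch \cite{BB04} in the wild case. We take the weights on the Betti side to be zero.

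\begin{theorem}\label{t:nah}
For $a\in\calR$ and $\tau\geq1$ there is a $\rho$-equivariant harmonic map $u$ into $\calS$, unique up to a constant factor, with the following behavior. On each sector it stays at bounded distance from the norm for which $e_j$ is orthogonal and
$$\log\|e_{j,i}\|=\tau\re q_i+\mu_i\arg z .$$
The tuple $\chi(\varphi^u)$ lies in $\VV$ and agrees along $D$ with that of $\frac12\diag(\tau\,dq_i-\ii\mu_i\,dz/z)$. For $\tau=1$ this construction is a homeomorphism from $\MB$ to the moduli space $\MD$ of stable parabolic Higgs bundles of parabolic degree zero with these polar parts, the weights being given by the arguments of the $t_i$.
\end{theorem}

For the class $x$ of $a$ we define
$$h_\tau(x)=\chi(\varphi^u/\tau)\in\VV .$$
The Hitchin map is $h=h_1$, and $\calA$ is the translate of $\VV_0$ containing its image. The space $\MD$ is quasi-projective and $h$ is a proper morphism on it \cite{Yo93}.

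\subsubsection{Estimates for harmonic maps}
We use the following standard facts about maps from a surface to $\calS$.
\begin{itemize}
\item[(H1)] The equivariant Dirichlet problem on a compact surface with boundary has a unique solution, and it minimizes energy \cite{Ha75}, \cite{KS93}.
\item[(H2)] The gradient of a harmonic map at the center of a unit disk is bounded by a constant times the square root of its energy, and also by a constant times the diameter of its image \cite{KS93}, \cite{Ch80}.
\item[(H3)] If $u$ is harmonic, then $\Delta\dist(u,w)\geq-|\Delta w|$ weakly, where $\Delta w$ is the tension field. If $u$ and $v$ are harmonic, then $\frac12\Delta\dist(u,v)^2\geq|du-\Pi\,dv|^2$. Here $\Pi$ is parallel transport along the geodesic from $v$ to $u$, and it acts on matrices by conjugation. Both inequalities come from the second variation formula.
\item[(H4)] (Simpson's estimate; see \cite[\S2]{Mo16}.) If the eigenvalues of $\varphi^u(\partial_z)$ have modulus at most $\lambda$ on a disk of radius $\varrho$, then $|du|\leq C_n(\lambda+1/\varrho)$ at the center.
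\item[(H5)] An ultralimit of locally uniformly Lipschitz harmonic maps into complete $\mathrm{CAT}(0)$ spaces is harmonic, that is, locally energy minimizing \cite[\S3]{KS97}. The squared distance between two harmonic maps into such a space is subharmonic \cite{KS93}.
\end{itemize}

\subsubsection{Dual boundary complexes}
Call a variety \emph{ruled} if it has a finite filtration by closed subsets whose successive differences have the form $\mathbb A^1\times Y$.

\begin{theorem}[Simpson {\cite[\S2]{Si16}}]\label{t:simpson}
Removing a proper closed ruled subset from a smooth connected quasi-projective variety does not change the homotopy type of its dual boundary complex. For smooth connected $Y$, the dual boundary complex of $\mathbb A^1\times Y$ is contractible.
\end{theorem}

\begin{theorem}[Su \cite{Su23}]\label{t:su}
Suppose that all punctures are tame, that the semisimple conjugacy classes are generic, and that at least one is regular. If $\MB$ is non-empty, then $\DD\simeq S^{d-1}$.
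\end{theorem}

\subsubsection{Glossary of notation}
\begin{center}
\begin{tabular}{ll}
$X_s$ & the compact surface obtained by removing $\{|z|>s\}$ at each puncture\\
$\gamma_s$, $\Omega_{r,s}$ & the circles $\{|z|=s\}$ and the annuli $\{r\leq|z|\leq s\}$\\
$B$ & a fixed closed coordinate disk in the interior of $X_1$\\
$u$ & the harmonic map of Theorem \ref{t:nah}\\
$f$, $w$ & the doubled exponents and the parachute map built from them\\
$u_s$ & the harmonic map on $X_s$ which agrees with $w$ on $\gamma_s$
\end{tabular}
\end{center}
Maps into $\calS$ are equivariant maps on universal covers. Their energies $E(\cdot,v)=\int|dv|^2$ are computed on the quotient.

\section{Factorization: Proof of Theorem \ref{t:factor}}\label{s:factor}

The proof has four stages.
\begin{itemize}
\item[\S\ref{s:setup}:] We define the parachute map and state the estimates deferred to \S\ref{s:toy}.
\item[\S\ref{s:exhaust}:] We approximate $h_\tau$ by means of the Dirichlet solutions $u_s$.
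\item[\S\ref{s:limit}:] We show that the limit of $h_\tau$ along a degeneration depends only on a valuation.
\item[\S\ref{s:together}:] We pass from valuations to the dual complex.
\end{itemize}

\subsection{Set-up}\label{s:setup}
Fix $K>0$ and consider pairs $(a,\tau)$ with
\begin{equation}\label{e:range}
\tau\geq1,\qquad |a|\leq K\tau .
\end{equation}
We choose a large radius $r=r(K)$. Constants $C$ may depend on $K$, $r$ and the local data, but not on $a$, $\tau$ or $s$.

On each end, double the exponents across $\gamma_r$:
\begin{equation}\label{e:f}
f_i(z)=\tau\big(\re q_i(z)+\re q_i(r^2/\overline z)\big)+\mu_i\arg z,\qquad |z|\geq r .
\end{equation}
The map $f=(f_1,\dots,f_n)$ is harmonic, and its normal derivative vanishes on $\gamma_r$. At a wild puncture, for $\vartheta=\arg z$ in a fixed bounded interval,
\begin{equation}\label{e:lead}
f_i=\tau\big(|z|^k+r^{2k}|z|^{-k}\big)\re(c_ie^{\ii k\vartheta})+O(\tau|z|^{k-1}).
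\end{equation}
The implied constant is independent of $r$, and the formula may be differentiated in $\vartheta$.

Choose $\eta>0$ so that the numbers $\re(c_ie^{\ii k\vartheta})$ remain distinct for $|\vartheta-\vartheta_j|\leq\eta$. On this interval of angles, interpolate linearly from $e_{j-1}$ to $e_j$ with a smooth cutoff function of $\vartheta$. Elsewhere keep the basis of the sector. The \emph{parachute map} $w$ assigns to $z$ the norm for which the resulting basis is orthogonal, with lengths $e^{f_i(z)}$. It is equivariant by \eqref{e:stokes}.

\begin{lemma}\label{l:model}
If $r$ is large, then on $|z|\geq r$ we have
$$|\Delta w|+\big||dw|^2-|df|^2\big|\leq C|z|^{-3},$$
and the interpolation moves $w$ by a distance at most $C$. Moreover, $w$ has an equivariant $C\tau$-Lipschitz extension over $X_r$.
\end{lemma}

\begin{proof}
Where there is no interpolation, $w$ is the harmonic map $f$ into a flat. Near $\vartheta_j$, express the interpolated basis in terms of $e_{j-1}$, after dividing the $i$-th vector of each basis by $e^{f_i}$. The resulting matrix is unipotent. Each off-diagonal entry is a product of the cutoff, a constant of size at most $e^{2K\tau}$, and a factor $e^{f_l-f_i}$ with $b_{j,l}<b_{j,i}$. By \eqref{e:lead}, the last factor is at most $e^{-2c\tau|z|^k}$ for a fixed $c>0$. If $cr^k\geq 2K$, these entries and their first two derivatives are bounded by $C\tau^2|z|^{2k}e^{-c\tau|z|^k}$. This proves the first assertions.

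For the extension, triangulate $X_r$ and send one lift of each interior vertex to $o$. Extend equivariantly, by geodesics over interior edges and by geodesic coning over triangles. The generators move $o$ by at most $C\tau$. On a fundamental domain the boundary values are $C\tau$-Lipschitz and lie within $C\tau$ of $o$. Convexity of the distance now gives the Lipschitz bound.
\end{proof}

For $s>r$ let $u_s$ be the harmonic map on $X_s$ equal to $w$ on $\gamma_s$. The following three lemmas are proved in \S\ref{s:toy}.

\begin{lemma}\label{l:energy}\emph{(The Energy Estimate)}
Under \eqref{e:range}, we have $E(X_r,u_s)\leq C\tau^2$ for all $s>r$, and $E(X_r,u)\leq C\tau^2$. In particular $\|h_\tau(x)\|\leq C$.
\end{lemma}

\begin{lemma}\label{l:proper}\emph{(Uniform Properness)}
For every $C_0$ there is $C_1$ with the following property. If $\tau\geq1$ and $\|h_\tau(x)\|\leq C_0$, then $x$ has a representative $a$ with $|a|\leq C_1\tau$ whose harmonic map sends a fixed base point to $o$.
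\end{lemma}

\begin{lemma}\label{l:core}\emph{(Bounded Core Lemma)}
Under \eqref{e:range}, the constant factor in $u$ can be chosen so that $\dist(u,w)\leq C\tau$ on all of $X\setminus P$.
\end{lemma}

\subsection{Uniform approximation on compacta}\label{s:exhaust}

\begin{lemma}\label{l:cutoff}
Let $\Lambda=\sup\dist(u,w)$, which is finite by Theorem \ref{t:nah}. Then $\dist(u,u_s)\leq\Lambda$ on $X_s$, and
$$\int_{X_r}|du-\Pi\,du_s|^2\leq\frac{\pi|P|\,\Lambda^2}{\log(s/r)} .$$
\end{lemma}

\begin{proof}
The function $\psi=\frac12\dist(u,u_s)^2$ is subharmonic, and is at most $\Lambda^2/2$ on $\gamma_s$. This gives the first claim. Let $\kappa$ equal $1$ on $X_r$ and $\log(s/|z|)/\log(s/r)$ on $\Omega_{r,s}$. By Green's formula, each end contributes to $\int\kappa\,\Delta\psi$ the difference between the means of $\psi$ on its two circles, multiplied by $2\pi/\log(s/r)$. Now apply (H3).
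\end{proof}

By Lemma \ref{l:energy} and (H2), both $|du|$ and $|du_s|$ are at most $C\tau$ on $B$. By Lemma \ref{l:core} we may take $\Lambda\leq C\tau$. Since $\Pi$ preserves characteristic polynomials, we obtain
\begin{equation}\label{e:approx}
\big\|h_\tau(x)-\chi(\varphi^{u_s}/\tau)\big\|_{L^1(B)}\leq\frac{C}{\sqrt{\log(s/r)}}
\end{equation}
throughout the range \eqref{e:range}. Note that $\|\cdot\|_{L^1(B)}$ is a norm on $\VV$. The Dirichlet solutions depend continuously on $(a,\tau)$, so \eqref{e:approx} shows that $h_\tau(x)$ is continuous in $(x,\tau)$.

\subsection{Limits in a building}\label{s:limit}

\subsubsection{Reading the Higgs field from distances}

\begin{lemma}\label{l:slow}
Given $C_0,\epsilon>0$ there is $\varrho$ with the following property. If $v$ is harmonic on a Euclidean disk of radius $\varrho$ and $|dv|\leq C_0$, then $|\nabla dv|+|[\varphi^v,(\varphi^v)^*]|\leq\epsilon$ at the center.
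\end{lemma}

\begin{proof}
Otherwise, after composing with isometries, a sequence of counterexamples converges smoothly on compact sets to a harmonic map $v:\C\rightarrow\calS$ with bounded gradient. By the Bochner formula, $\Delta|dv|^2$ is a positive combination of $|\nabla dv|^2$ and $|[\varphi^v,(\varphi^v)^*]|^2$. A bounded subharmonic function on $\C$ is constant, so both terms vanish. This is a contradiction.
\end{proof}

Consider a straight line with parameter $\sigma$, and let $A=dv(\partial_\sigma)$, acting on $\C^n$ or on an exterior power. For a fixed vector $y\neq0$ put
$$R=\frac{d}{d\sigma}\log\|y\|_v=\frac{\langle Ay,y\rangle}{\|y\|^2}.$$
Since $\nabla_\sigma y=Ay$, we have
\begin{equation}\label{e:rayleigh}
R'=\frac{\langle(\nabla_\sigma A)y,y\rangle+2\|(A-R)y\|^2}{\|y\|^2}\ \geq\ 2\dist(R,\spec A)^2-|\nabla_\sigma A| .
\end{equation}
Thus, when $\nabla_\sigma A$ is small, $R$ can cross a level inside a gap of the spectrum only upwards.

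\begin{lemma}\label{l:wkb}
Let $v_\nu$ be harmonic on $B$, with $|dv_\nu|\leq C\tau_\nu$ and $\tau_\nu\rightarrow\infty$. Suppose that along an ultrafilter the characteristic polynomials of $\varphi^{v_\nu}(\partial_z)/\tau_\nu$ converge, and let $\lambda_i(z)$ be the roots of the limit. Then for $z$ interior to $B$ and $|\xi|=1$,
$$\lim_{t\searrow0}\ \lim_\nu\ \frac{\vec d\big(v_\nu(z),v_\nu(z+t\xi)\big)}{t\,\tau_\nu}$$
is the decreasing rearrangement of $\big(2\re(\lambda_i(z)\xi)\big)_i$. In particular, the limiting vector distances determine the limiting polynomial.
\end{lemma}

\begin{proof}
Parameterize the segment by $z+\sigma\xi/\tau_\nu$, $0\leq\sigma\leq t\tau_\nu$. By Lemma \ref{l:slow}, $\nabla_\sigma A\rightarrow0$ and $\varphi^{v_\nu}/\tau_\nu$ is asymptotically normal, uniformly on the segment. Let $\Sigma$ be the set of sums of $m$ of the numbers $2\re(\lambda_i(z)\xi)$, and let $\ell=\max\Sigma$. For almost all $\nu$, the eigenvalues of $A$ on $\Lambda^m\C^n$ stay within $\epsilon$ of the corresponding sums, where $0<\epsilon=\epsilon(t)\rightarrow0$ as $t\rightarrow0$.

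Every $y$ has $R\leq\ell+\epsilon$. On the other hand, there is a level $c\in[\ell-C_n\epsilon,\ell-2\epsilon]$ at distance at least $2\epsilon$ from $\Sigma$. A top eigenvector of $A(0)$ starts with $R>c$, and by \eqref{e:rayleigh} it keeps $R>c$. Integrating, we find $d_1+\dots+d_m=t\tau_\nu(\ell+O(\epsilon))$, which proves the formula.

Finally, $\sum\lambda_i^m$ is the coefficient of $\xi^m$ in the trigonometric polynomial $\sum(2\re\lambda_i\xi)^m$. These power sums determine the polynomial.
\end{proof}

\subsubsection{Dependence on the valuation alone}
Choose a finite cover of $\MB$ by principal open sets with sections of $\calR\rightarrow\MB$. These data and the $F_l$ are defined over a countable subfield of $\C$. Let $\calO$ be the coordinate ring of $\MB$ over that subfield.

\begin{proposition}\label{p:limit}
Suppose that $\tau_\nu\rightarrow\infty$, that $x_\nu\in\MB$, and that the finite limit
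$$|F|_*=\lim_\nu|F(x_\nu)|^{1/\tau_\nu}$$
exists for every $F\in\calO$. Then $h_{\tau_\nu}(x_\nu)$ converges, and its limit depends only on $|\cdot|_*$.
\end{proposition}

\begin{proof}
The function $|\cdot|_*$ is a multiplicative non-archimedean seminorm. It makes the fraction field $\mathbb K$ of $\calO/\ker|\cdot|_*$ a valued field. The functions defining our open cover generate the unit ideal, so one of them has non-zero seminorm. The corresponding section gives representatives $a_\nu$ for large $\nu$, and also a framed Stokes representation over $\mathbb K$. The pairs $(a_\nu,\tau_\nu)$ eventually satisfy \eqref{e:range}, with $K$ depending only on $|\cdot|_*$.

Fix $s>r$. Let $w_\nu$ be the parachute maps and $v_\nu$ the Dirichlet solutions on $X_s$.

(1) \emph{The limiting map.} Choose a non-principal ultrafilter, and let $\calB$ be the ultralimit of $(\calS,\dist/\tau_\nu,o)$. It is a complete $\mathrm{CAT}(0)$ space, with a vector distance and an action of $\pi_1(X\setminus P)$. By Lemmas \ref{l:core} and \ref{l:cutoff}, $\dist(v_\nu,w_\nu)\leq C\tau_\nu$. By (H2) and (H5), the $v_\nu$ converge to an equivariant map $v$ into $\calB$ which is harmonic in the interior. On $\Omega_{r,s}$, the function $\dist(v_\nu,w_\nu)$ has Laplacian at least $-C$ and vanishes on $\gamma_s$. A radial barrier bounds it by $C_s\tau_\nu(s-|z|)$. So $v$ is continuous up to $\gamma_s$.

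(2) \emph{The building of $\mathbb K$.} A basis $e$ of $\mathbb K^n$, represented by rational functions, gives bases $e(x_\nu)$ of $\C^n$. For $\beta\in\R^n$, let $[e,\beta]\in\calB$ be the limit of the norms making $e(x_\nu)$ orthogonal with lengths $e^{\tau_\nu\beta_i}$. If $e'=eG$ with $G\in\GL_n(\mathbb K)$, the vector distance from $[e',\beta']$ to $[e,\beta]$ satisfies
$$d_1+\dots+d_m=\max_{|I|=|J|=m}\Big(\log|\det G_{IJ}|_*+\sum_{i\in I}\beta_i-\sum_{j\in J}\beta'_j\Big).$$
Indeed, an operator norm on $\Lambda^m\C^n$ is comparable to the largest matrix entry. So these points form a copy of the building of diagonalizable norms on $\mathbb K^n$. Any two of them lie in a common flat $[e,\R^n]$ \cite{Pa00}, so their closure $\calB_0$ is convex.

The space $\calB_0$, its vector distance, and the action on it depend only on $|\cdot|_*$. So do the boundary values of $v$: by Lemma \ref{l:model} they are the points $[e_j,\beta(z)]$ with $\beta_i(z)=\re q_i(z)+\re q_i(r^2/\overline z)$.

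(3) \emph{Uniqueness.} Let $v'$ be the map into $\calB'$ obtained from any other sequence with the same seminorm, and any other ultrafilter. Glue $\calB$ to $\calB'$ along $\calB_0$. By Reshetnyak's gluing theorem, the result is a complete $\mathrm{CAT}(0)$ space in which both are convex. Hence $v$ and $v'$ remain harmonic in it. Their squared distance is a subharmonic function on $X_s$ vanishing on $\gamma_s$. Thus $v=v'$, and this map takes values in $\calB_0$.

By Lemma \ref{l:wkb}, the two ultralimits of $\chi(\varphi^{v_\nu}/\tau_\nu)$ agree on $B$. By \eqref{e:approx}, the two ultralimits of the bounded sequences $h_{\tau_\nu}(x_\nu)$ differ by at most $C/\sqrt{\log(s/r)}$. Letting $s\rightarrow\infty$, we see that they are equal.
\end{proof}

\subsection{From valuations to the dual complex}\label{s:together}

\begin{proof}[Proof of Theorem \ref{t:factor}]
Fix a linear projection $\VV\rightarrow\VV_0$, and let $H_\tau(x)$ be the image of $h_\tau(x)$. The projection identifies $\calA$ with $\VV_0$, so we may take $\overline h=H_1/\|H_1\|$. The restriction of $h_\tau(x)$ to $D$ is bounded for $\tau\geq1$, hence $\|h_\tau\|\leq\|H_\tau\|+C$. By Lemma \ref{l:proper} there is $K_0$ such that
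$$|x|\geq K_0\tau\quad\Longrightarrow\quad\|H_\tau(x)\|>1 .$$
On $\{|x|\geq K_0\}$, increase $\tau$ linearly from $1$ to $|x|/K_0$. This is a homotopy in $\VV_0\setminus\{0\}$ from $H_1$ to
$$G(x)=H_{|x|/K_0}(x),\qquad\text{and }\|G\|>1 .$$

For $F\in\calO$ consider the bounded function $\ell_F(x)=\log^+|F(x)|/|x|$. Let $\Xi\subset\R^{\calO}$ be the set of limits of $\ell(x)=(\ell_F(x))_F$ along sequences leaving all compact sets. It is compact and metrizable. Along a sequence converging to a point of $\Xi$, some $\ell_{F_l}$ has a positive limit. The limits of the $\ell_{FF_l^m}$, $m\geq0$, then determine $\lim\log|F(x)|/|x|\in[-\infty,\infty)$ for every $F$.

By Proposition \ref{p:limit}, $G$ converges along such a sequence to a limit depending only on the point of $\Xi$. A diagonal argument shows that the resulting function on $\Xi$ is continuous. By the Stone--Weierstrass theorem there is a polynomial map $\Psi$, involving finitely many of the $\ell_F$, such that $\|G-\Psi\circ\ell\|<\frac12$ outside a compact set.

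Choose the compactification so that these finitely many functions $F$, and the $F_l$, extend to morphisms to $\mathbb P^1$. If $m_i(F)\geq0$ is the order of the pole of $F$ along $E_i$, then
$$\log^+|F|=\sum_im_i(F)\,y_i+O(1),\qquad |x|=\sum_in_i\,y_i+O(1).$$
Here $n_i=\sum_lm_i(F_l)$ is positive, because $|x|$ is proper. Define a continuous map on $\DD$ by
$$\Phi_0(y)=\Psi\left(\Big(\frac{\sum_im_i(F)\,y_i}{\sum_in_i\,y_i}\Big)_F\right).$$
Then $\|G-\Phi_0\circ\alpha\|<\frac23$ near infinity. Since $\alpha$ is onto there, $\Phi_0$ never vanishes. The straight-line homotopy from $G$ to $\Phi_0\circ\alpha$ avoids zero, so $\Phi=\Phi_0/\|\Phi_0\|$ has the required property.
\end{proof}

\section{Equivalence: Proof of Theorem \ref{t:equiv}}\label{s:equiv}

We first show that $\overline h$ defines an indivisible cohomology class. We then show that $\DD$ is a homotopy sphere. Together these force $\Phi$ to have degree $\pm1$.

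\subsection{A rational section of the Hitchin map}

\begin{lemma}\label{l:section}
The space $\MB$ is non-empty and connected. The pullback by $\overline h$ of a generator of $H^{d-1}(S^{d-1};\Z)$ is not divisible by any integer other than $\pm1$.
\end{lemma}

\begin{proof}
The line bundle $L^n(-D)$ has degree $n(2g-2)+(n-1)\deg D$. Under our hypotheses this is at least $2g$, so the bundle is globally generated. Its sections vary the constant term of the characteristic polynomial within $\calA$.

By Bertini's theorem, the spectral curve $\Sigma_b$ of a general $b\in\calA$, lying in the total space of $L$, is smooth away from $D$. Over a wild puncture it is smooth because the roots are simple. Over a tame puncture it is smooth because the derivative of the constant term can be varied freely. It is connected since $\deg L>0$.

By the spectral correspondence \cite{BNR89}, the fiber $h^{-1}(b)$ is $\mathrm{Pic}^e(\Sigma_b)$ for a fixed integer $e$. Indeed, stability is automatic because $\Sigma_b$ is irreducible. The parabolic structure is determined, since the Higgs field is a cyclic matrix at each puncture and so has exactly one invariant flag for each ordering of its eigenvalues.

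Choose one of the prescribed eigenvalues over one puncture. It is a point $p_0$ lying on every spectral curve, so $b\mapsto\calO_{\Sigma_b}(e\,p_0)$ is a rational section of $h$. The closure $Z\subset\MD$ of its image maps properly and birationally onto $\calA$. The coboundary map $H^{d-1}(N)\rightarrow H^d_c(\MB)$ sends our class to the pullback of a generator of $H^d_c(\calA;\Z)$. This takes the value $\pm1$ on the Borel--Moore class of $Z$, which proves indivisibility.

Finally, $\MB$ is affine, so it has no homology above degree $d$. Compact subvarieties of $\MD$ have non-zero homology classes, so the fibers of $h$ have complex dimension at most $d/2$. Hence every component of $\MD$ dominates $\calA$. The general fiber is connected, so there is only one component.
\end{proof}

\subsection{The dual complex in the wild case}
We follow the strategy of \cite{Si16} and \cite{Su23}, removing ruled subsets until a torus remains. We organize the removal by an ideal triangulation, as in \cite{FG06}.

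\begin{lemma}\label{l:ruled}
Let $\widetilde Z\rightarrow Z$ be a principal bundle for a torus $T'$. Suppose that the action extends to a semidirect product $T'\ltimes\C$, and that $\C$ has no fixed point. Then $Z$ is ruled.
\end{lemma}

\begin{proof}
A stabilizer meets $\C$ trivially, so it embeds in $T'$. It is therefore diagonalizable, hence conjugate into $T'$, hence trivial. By Rosenlicht's cross-section theorem for connected solvable groups, a non-empty invariant open subset of $\widetilde Z$ has the form $(T'\ltimes\C)\times Y$, with $Y$ smooth and connected. Its image in $Z$ is $\mathbb A^1\times Y$. Continue by Noetherian induction.
\end{proof}

\begin{proposition}\label{p:sphere}
If some puncture is wild, then $\DD\simeq S^{d-1}$.
\end{proposition}

\begin{proof}
Replace each wild puncture by a boundary circle with marked points at the angles $\vartheta_j$. Regard the tame punctures as interior marked points. A point of $\MB$ is then a local system with a flat flag at each marked point: the flag $\calF_j$ on the boundary, and the flag spanned by $e_1,\dots,e_n$ at a tame puncture. The flags at the ends of each boundary edge are transverse, and the numbers $t_{p,i}$ are prescribed. If we drop this last requirement, the $t_{p,i}$ become nowhere vanishing regular functions on any algebraic family. So they are constant along affine lines, and are monomials on tori.

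Choose an ideal triangulation with these marked points as vertices; this is possible since $\deg L>0$. Order its interior edges so that an initial segment of the list cuts the surface into a polygon. The remaining edges are diagonals of that polygon.

(1) \emph{Edges.} Suppose we have restricted to the open set where the flags are transverse along all edges preceding an edge $\varepsilon$. We claim that the closed subset where transversality fails along $\varepsilon$ is ruled.

Frame the local system by a basis adapted to the two flags of one boundary edge. This gives a principal $T/\C^*$-bundle. Transport the frame to $\varepsilon$ along a path which does not cross $\varepsilon$. Let $\calF,\calF'$ be the flags at the ends of $\varepsilon$, and let $\calF^0$ be the standard flag. Stratify by the Schubert cell of $\calF$ and by the relative position $\omega$ of $\calF,\calF'$. The Bruhat order filters these strata by closed subsets.

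On each stratum, the Bruhat normal form gives a regular function $G$ with values in $\GL_n$ such that $(\calF,\calF')=G(\calF^0,\omega\calF^0)$. It is $T$-equivariant, up to right multiplication by $T$. As $\omega$ is not the longest permutation, some root subgroup $U\cong\C$ fixes both $\calF^0$ and $\omega\calF^0$. Cut the local system along $\varepsilon$ and reglue it by elements of $GUG^{-1}$. This is an action of $\C$ on the stratum, normalized by $T$. It preserves the earlier transversality conditions and the $t_{p,i}$.

Suppose that some regluing gives an isomorphic framed object. The isomorphism is the identity on the component of the cut surface which carries the frame. If $\varepsilon$ does not separate, the regluing is therefore trivial. If $\varepsilon$ separates, the isomorphism on the other component is the unipotent regluing element or its inverse. That component contains a side of the polygon, so this element preserves two transverse flags, and again it is trivial. Lemma \ref{l:ruled} proves the claim.

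(2) \emph{Triangles.} We are left with the open set where the flags are transverse along every edge. Choosing an adapted basis on each edge gives a principal bundle over it, for the torus $T'=T^{\{\text{edges}\}}/\C^*$.

On one triangle, use the basis of one side as a frame. The opposite flag lies in the variety $W$ of flags transverse to both the standard flag and its opposite. Each of the other two bases is specified by an element of $T$, by comparing it with the frame on the graded pieces of their common flag. So our bundle is the level set of the functions $t_{p,i}$ in a product of copies of $W\times T^2$, one for each triangle.

The Deodhar decomposition \cite{De85}, \cite{MR04} filters $W$ by closed $T$-invariant subsets whose differences are cells $(\C^*)^l\times\C^m$. The torus acts on the coordinates by characters. Exactly one cell has $m=0$, and it is open. On any product cell with an affine coordinate, translation in that coordinate preserves the $t_{p,i}$, and Lemma \ref{l:ruled} applies. On the open product cell the $t_{p,i}$ are monomials, and $T'$ acts by translations. What remains of $\MB$ is therefore an open subset which is a finite disjoint union of tori.

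(3) \emph{Conclusion.} By Lemma \ref{l:section}, $\MB$ is irreducible, so there is at most one such torus. If there were none, Theorem \ref{t:simpson} would make $\DD$ contractible. Then $\overline h$ would be null-homotopic by Theorem \ref{t:factor}, contrary to Lemma \ref{l:section}. So $\DD$ is homotopy equivalent to the dual boundary complex of $(\C^*)^d$, which is $S^{d-1}$.
\end{proof}

\subsection{The degree of $\Phi$}

\begin{proof}[Proof of Theorem \ref{t:equiv}]
By Theorem \ref{t:su} or Proposition \ref{p:sphere}, $\DD\simeq S^{d-1}$. By Theorem \ref{t:factor}, the class of Lemma \ref{l:section} is divisible by $\deg\Phi$. Hence $\deg\Phi=\pm1$, and $\Phi$ is a homotopy equivalence.
\end{proof}

\section{Example: twisted ideal polygons}\label{s:example}

Let $X\setminus P=\C$ and $n=2$. Take $(q_1,q_2)=(z^k,-z^k)$ with $k\geq3$, and $(t_1,t_2)=(t,t^{-1})$ with $t\neq1$. The flags $\calF_j$ are $2k$ points of $\C\mathbb P^1=\partial\mathbb H^3$, with consecutive points distinct. Thus $\MB$ is a space of twisted ideal $2k$-gons up to isometry, with one multi-ratio fixed by $t$, and $d=2k-4$.

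The harmonic map sends $\C$ to $\mathbb H^3$, and on the $j$-th sector it follows the $j$-th side of the polygon. These are the three-dimensional relatives of the Scherk maps used in \cite{Hu16}. Up to a constant factor, the Hopf differential is
$$\big(k^2z^{2k-2}-2\ii k\mu_1z^{k-2}+Q(z)\big)\,dz^2,\qquad\deg Q\leq k-3,$$
and the Hitchin map sends the polygon to $Q\in\C^{k-2}$.

When the polygon degenerates, the growth rates of its cross-ratios define a metric tree with $2k$ infinite legs. The limiting maps of \S\ref{s:limit} are harmonic maps into this tree. Our theorems say that $\DD\simeq S^{2k-5}$, and that under this identification $\alpha$ is homotopic to $Q/\|Q\|$. The case $k=3$ is the Painlev\'e II space, one of those treated in \cite{NS22}.

\section{The free boundary problem and the three estimates}\label{s:toy}

It remains to prove Lemmas \ref{l:energy}, \ref{l:proper} and \ref{l:core}. From \S\ref{s:factor} we use only Lemmas \ref{l:model}, \ref{l:cutoff} and \ref{l:slow} and inequality \eqref{e:rayleigh}, none of which depends on them.

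\subsection{The parachute inequality}

\begin{lemma}\label{l:parachute}
Let $r$ be large. If $v$ is a smooth equivariant map on $\Omega_{r,s}$ which agrees with $w$ on $\gamma_s$, with no condition on $\gamma_r$, then
$$E(\Omega_{r,s},v)\geq\int_{\Omega_{r,s}}|df|^2 .$$
\end{lemma}

By Lemma \ref{l:model}, $w$ attains this bound up to an additive constant. So $w$ nearly solves Huang's partially free boundary value problem.

\begin{proof}
Consider a wild end, and divide the annulus into the pieces
$$U_j=\{|\arg z-\vartheta_j|\leq\pi/2k\}.$$
On $U_j$ define $\beta^j=(\beta^j_1,\dots,\beta^j_n)$ as follows: $\beta^j_i(z)$ is the logarithm of the distance, in the norm $v(z)$, from $e_{j,i}$ to the span of those $e_{j,l}$ with $b_{j,l}<b_{j,i}$. By \eqref{e:stokes}, the basis $e_{j-1}$ and the interpolated bases give the same function. Hence $\beta^j=f$ on $\gamma_s$. By equivariance, the functions $\beta^j-f$ descend to the annulus.

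In a $v$-orthonormal basis adapted to $\calF_j$, the one-forms $d\beta^j_i$ are the diagonal entries of $dv$. Therefore, on $U_j$,
\begin{equation}\label{e:calib}
|dv|^2\geq|d\beta^j|^2\geq|df|^2+2\langle d(\beta^j-f),df\rangle .
\end{equation}
Integrate the last inner product by parts and sum over $j$. There is no interior term, because $f$ is harmonic. There is no term on $\gamma_s$, where $\beta^j=f$. There is none on $\gamma_r$, because doubling has made the normal derivative of $f$ vanish. Each ray $U_j\cap U_{j+1}$ contributes
\begin{equation}\label{e:ray}
\int_r^s\sum_i(\beta^j_i-\beta^{j+1}_i)\,\partial_\vartheta f_i\ \frac{d|z|}{|z|}.
\end{equation}

We claim that the integrand is non-negative. Reindex so that $b_{j,1}<\dots<b_{j,n}$, and write $e_i$ for $e_{j,i}$. Both $\beta^j$ and $\beta^{j+1}$ can be computed from this basis, taken in opposite orders. Thus
$$\psi_m:=\sum_{i\leq m}(\beta^j_i-\beta^{j+1}_i)=\log\frac{\|e_1\wedge\dots\wedge e_m\|_v\,\|e_{m+1}\wedge\dots\wedge e_n\|_v}{\|e_1\wedge\dots\wedge e_n\|_v}\ \geq0,$$
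and $\psi_n=0$. On the ray, where $\vartheta=\vartheta_j+\pi/2k$, differentiating \eqref{e:lead} gives
$$\partial_\vartheta f_i=-k\tau\big(|z|^k+r^{2k}|z|^{-k}\big)\,b_{j,i}+O(\tau|z|^{k-1}).$$
For large $r$ this decreases with $i$. The sum in \eqref{e:ray} equals $\sum_{m<n}\psi_m(\partial_\vartheta f_m-\partial_\vartheta f_{m+1})$, so the claim follows. With \eqref{e:calib}, this proves the inequality on a wild end.

On a tame end, use the invariant flag spanned by $e_1,\dots,e_n$ on the whole annulus. The argument is the same, and there are no rays.
\end{proof}

\subsection{The Energy Estimate}

\begin{proof}[Proof of Lemma \ref{l:energy}]
The map $u_s$ is a competitor in Lemma \ref{l:parachute}, and $w$ is a competitor in the Dirichlet problem solved by $u_s$. Using Lemma \ref{l:model}, we get
$$E(X_r,u_s)+\int_{\Omega_{r,s}}|df|^2\ \leq\ E(X_s,u_s)\ \leq\ E(X_s,w)\ \leq\ C\tau^2+\int_{\Omega_{r,s}}|df|^2 .$$
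So $E(X_r,u_s)\leq C\tau^2$. For fixed $(a,\tau)$, Lemma \ref{l:cutoff} shows that $E(X_r,u_s)\rightarrow E(X_r,u)$ as $s\rightarrow\infty$. Hence $u$ satisfies the same bound. By (H2), $|du|\leq C\tau$ on $B$, so $h_\tau(x)$ is bounded in $\VV$.
\end{proof}

\subsection{Uniform Properness}

\begin{proof}[Proof of Lemma \ref{l:proper}]
In this proof constants depend on $C_0$. By (H4), $|du|\leq C\tau$ on any fixed compact subset of $X\setminus P$. Choose coordinates on $\C^n$ so that $u$ sends the base point to $o$. The images of the generators and their inverses then have norm at most $e^{C\tau}$. It remains to control the bases.

At a tame puncture, the projections onto the eigenlines are fixed polynomials in $\rho(\delta_p)$. So a basis of unit eigenvectors has inverse of norm at most $e^{C\tau}$.

At a wild puncture, use the local coordinate $\zeta=z^k$. The tuple $h_\tau(x)$ is bounded and has the prescribed value at $p$, where its roots are simple. So the eigenvalues of $\varphi^u(\partial_\zeta)/\tau$ tend to the numbers $c_i/2$ as $\zeta\rightarrow\infty$, uniformly in $x$ and $\tau$. By (H4), the gradient of $u$ in the coordinate $\tau\zeta$ is bounded for large $|\zeta|$.

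Fix $j$, reindex so that $b_{j,1}<\dots<b_{j,n}$, and let $3\epsilon$ be the smallest gap between these numbers. For a constant $c>0$, consider the line
$$\zeta(\sigma)=e^{\ii k\vartheta_j}(\sigma/\tau+\ii c),\qquad\sigma\in\R,$$
in the $j$-th sector. It is asymptotic to the direction $\vartheta_j$ as $\sigma\rightarrow+\infty$, and to $\vartheta_{j+1}$ as $\sigma\rightarrow-\infty$. Put $A=du(\partial_\sigma)$. By Lemma \ref{l:slow} we can choose $c$, independently of $x$ and $\tau$, so that two things hold along the whole line: the eigenvalues of $A$ are within $\epsilon/2$ of the $b_{j,i}$, and $|\nabla_\sigma A|<\epsilon^2/2$. By \eqref{e:rayleigh}, the function $R$ of any vector can then cross the levels $b_{j,m}+\epsilon$ and $b_{j,m+1}-\epsilon$ only upwards.

Let $y\neq0$ lie in the span of $e_{j,1},\dots,e_{j,m}$. By the asymptotics in Theorem \ref{t:nah}, the average of $R$ over $[0,\sigma]$ has a limit at most $b_{j,m}$ as $\sigma\rightarrow\infty$. Hence $R(0)\leq b_{j,m}+\epsilon$. If instead $y$ lies in the span of $e_{j,m+1},\dots,e_{j,n}$, the average over $[-\sigma,0]$ has a limit at least $b_{j,m+1}$. Hence $R(0)\geq b_{j,m+1}-\epsilon$.

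Since $A(0)$ is bounded, the angle between these two subspaces in the norm $u(\zeta(0))$ is bounded below. This holds for every $m$, so the projections onto the lines $\C e_{j,i}$ are bounded in that norm. The point $\zeta(0)$ lies in a fixed compact set. For $0\leq j\leq2k$, these projections therefore have standard norm at most $e^{C\tau}$.

Normalize the $e_{0,i}$ to be unit vectors. By \eqref{e:stokes}, $e_{j,i}$ is the projection of $e_{j-1,i}$ onto $\C e_{j,i}$, and conversely. So all the bases and their inverses have norm at most $e^{C\tau}$.
\end{proof}

\subsection{The Bounded Core Lemma}

\begin{proof}[Proof of Lemma \ref{l:core}]
By Lemmas \ref{l:energy} and \ref{l:proper}, the class of $a$ has another representative $a'$, with $|a'|\leq C\tau$, whose harmonic map sends the base point to $o$. Let $G\in\mathrm{PGL}_n$ be the change of coordinates from $a'$ to $a$. Since $\calR\rightarrow\MB$ is a principal bundle, $G$ is a regular function of $(a,a')$ on the affine variety $\calR\times_{\MB}\calR$. This is where genericity enters the estimate. It follows that $\log(\|G\|\,\|G^{-1}\|)\leq C\tau$. After multiplying $u$ by a constant, its value at the base point is thus within $C\tau$ of $o$.

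Both $u$ and $w$ are $C\tau$-Lipschitz over $X_r$, by (H4) and Lemma \ref{l:model}. So $\dist(u,w)\leq C\tau$ on $X_r$. On each end, (H3) and Lemma \ref{l:model} show that $\dist(u,w)+C/|z|$ is subharmonic for $|z|\geq r$. It is bounded, by Theorem \ref{t:nah}, so it does not exceed its maximum on $\gamma_r$.
\end{proof}

\section{Concluding remarks}

Our results do not cover compact curves, non-regular conjugacy classes or ramified irregular types. The limiting argument of \S\ref{s:limit} makes little use of regularity, but both halves of \S\ref{s:equiv} depend on a puncture carrying a full flag. Such a puncture marks a point on the spectral curve, and it gives access to a cell decomposition.

\begin{question}
For the twisted character variety of a compact curve, is the dual boundary complex a homotopy sphere, and can the degree of the comparison map be computed without a rational section?
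\end{question}

Proposition \ref{p:limit} contains more than a homotopy class, since it assigns a definite spectral curve to each limiting valuation. In the wild case, the torus found in Proposition \ref{p:sphere} supplies a copy of $\R^d$ consisting of monomial valuations. An affirmative answer to the following would be a higher rank analogue of the Hubbard--Masur theorem.

\begin{question}
Is the limit of $h_\tau$ a homeomorphism from this copy of $\R^d$ onto a translate of $\VV_0$?
\end{question}

\end{document}
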